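\documentclass[a4paper, 10pt]{amsart}

\usepackage{amssymb, mathtools}
\usepackage[colorlinks, allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{exm}[thm]{Example}
\newtheorem*{prob}{Problem}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ideala}{\mathfrak{a}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Integral group rings of nilpotent groups]{Finitely generated nilpotent groups are determined by their integral group rings}
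\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Roggenkamp and Scott solved the Integral Isomorphism Problem for finite nilpotent groups.
We solve it for all finitely generated nilpotent groups: if $G$ is such a group and $\ZZ G \cong \ZZ H$, then $G \cong H$.
The proof approximates a group base over the rings $\ZZ/p^k\ZZ$, and it also shows that a finite $p$-group of exponent $p^e$ is determined by its group algebra over $\ZZ/p^{e+1}\ZZ$.
\end{abstract}

\maketitle

\section{Introduction}

A group $G$ is determined by its integral group ring if every group $H$ with $\ZZ G \cong \ZZ H$ is isomorphic to $G$.
Higman's work on units~\cite{Higman40} gives this property for finite abelian groups and for locally indicable groups.
Roggenkamp--Scott~\cite{RoggenkampScott87} established it for finite nilpotent groups, and Weiss~\cite{Weiss88} found an approach through permutation lattices.
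It fails for finite solvable groups by Hertweck~\cite{Hertweck01}.
Moreover, Hertweck's counterexample to the normalizer problem and a construction of Mazur~\cite{Mazur95} provide a finite metabelian group $X$ for which $X \times \ZZ$ is not determined (see also~\cite{RoggenkampZimmermann95}).

Much less has been known about infinite nilpotent groups with torsion.
R\"ohl proved that $\ZZ G$ determines whether $G$ is nilpotent; see \cite{Furukawa87} for this and related results.
Addressing a problem of Sehgal, Jespers--Juriaans~\cite{JespersJuriaans00} showed that the class of a finitely generated nilpotent group without $2$-torsion is determined.
Their work and that of Ritter--Sehgal~\cite{RitterSehgal83} settle the isomorphism problem for finitely generated nilpotent groups of class two.
To our knowledge, the problem for arbitrary class has remained open.
One obstacle is that the conjugacy theorems of the finite case break down: by Marciniak--Sehgal~\cite{MarciniakSehgal96}, a normalized torsion unit of $\ZZ G$ need not be conjugate in $\QQ G$ to a group element when $G$ is infinite and nilpotent.
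We solve the problem for all finitely generated nilpotent groups, as a case of the following result.

\begin{main}\label{main:A}
Let $G$ be a group with a finite nilpotent normal subgroup $T$ such that $Q = G/T$ is torsion-free and the units of $\ZZ Q$ are the elements $\pm q$ with $q \in Q$.
If $H$ is a group with $\ZZ G \cong \ZZ H$, then $G \cong H$.
In particular, every finitely generated nilpotent group is determined by its integral group ring.
\end{main}

This also answers Sehgal's question on the nilpotency class for all finitely generated groups.
The group $X \times \ZZ$ shows that $T$ cannot be allowed to be metabelian instead of nilpotent.
Nilpotent groups with an infinite torsion subgroup are not treated here.

One step of our argument resembles the proof by Margolis--Sakurai~\cite{MargolisSakurai25} that the known counterexamples to the Modular Isomorphism Problem, first found in~\cite{GarciaLucasMargolisDelRio22}, have non-isomorphic group algebras over $\ZZ/4\ZZ$.
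They approximate a second group base modulo powers of an ideal containing~$2$.
In characteristic~$4$ the linear term of $(1 + Y)^2$ survives, and this puts strong polynomial conditions on the leading coefficients.
We use a similar expansion for matrices over $\ZZ/p^k\ZZ$ for all $p$ and $k$.
For finite groups it has the following consequence.

\begin{main}\label{main:B}
Let $G$ be a finite $p$-group of exponent $p^e$ and $H$ a group.
\begin{enumerate}
\item[(a)] For $k \geq 1$, every normalized isomorphism $(\ZZ/p^{k+e}\ZZ)G \to (\ZZ/p^{k+e}\ZZ)H$ agrees modulo $p^k$ with a group isomorphism followed by an inner automorphism.
In particular, its reduction modulo $p^k$ lifts to the $p$-adic integers.
\item[(b)] Suppose that $G$ has a normal subgroup $N$ of exponent $p^d$ with $C_G(N) \leq N$.
If $(\ZZ/p^{d+1}\ZZ)G \cong (\ZZ/p^{d+1}\ZZ)H$, then $G \cong H$.
\end{enumerate}
\end{main}

That some finite modulus suffices follows from \cite{RoggenkampScott87, Weiss88} and a Maranda-type theorem \cite[(III.5.10)]{Sehgal78}, but the modulus obtained in that way depends on the order of $G$.
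The number $k + e$ in (a) is optimal for all $p$, $k$ and $e \geq 1$.

In Section~\ref{sec:Preliminaries} we construct a retraction onto $G$ from a group of modular units normalizing a finite $p$-subgroup.
The approximation is carried out in Section~\ref{sec:Approximation} and yields a form of Weiss' theorem over $\ZZ/p^k\ZZ$.
Theorem~\ref{main:A} is proved in Section~\ref{sec:Main}, by matching the torsion of the two group bases modulo $p$ and then applying the retraction.
Theorem~\ref{main:B} is proved in Section~\ref{sec:Finite}.

\section{Preliminaries}\label{sec:Preliminaries}

Throughout, $p$ is a prime, $R_k = \ZZ/p^k\ZZ$ for $k \geq 1$, and $F = R_1$.
The center of a group $G$ is $Z(G)$ and the centralizer of a subgroup $T$ is $C_G(T)$.
The augmentation ideal of a group algebra $RT$ is $\Delta(RT)$.
A unit is normalized if its augmentation is~$1$, and a homomorphism of group algebras is normalized if it preserves augmentations.
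Any isomorphism can be normalized by dividing the image of each group element by its augmentation.
If $T \trianglelefteq G$, then $\Delta(RT)RG$ is the kernel of $RG \to R[G/T]$.
This ideal is nilpotent when $T$ is a finite $p$-group and $R = R_k$.
For any subgroup $T$ and $g \in G$, we have $g - 1 \in \Delta(RT)RG$ if and only if $g \in T$.

Modules are not assumed to be finitely generated.
For a finite $p$-group $P$, an $R_kP$-module $M$ is a permutation module if it has an $R_k$-basis stable under $P$.
For $T \trianglelefteq P$ we write $M_T = M/\Delta(R_kT)M$.
If a permutation module is free over $R_kT$, then $T$ acts freely on each stable basis $X$, and $X/T$ is a basis of $M_T$.
Recall also that projective modules over local rings are free.

We begin with two standard facts, included for lack of a reference in exactly this form.

\begin{lem}\label{lem:summand}
Let $P$ be a finite $p$-group.
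\begin{enumerate}
\item[(a)] Direct summands of permutation $R_kP$-modules are permutation modules.
\item[(b)] Every $R_kP$-module $M$ is a direct sum of a permutation module and a module without direct summands of the form $R_k[P/V]$, $V \leq P$.
\end{enumerate}
\end{lem}
\begin{proof}
The finite module $R_k[P/V]$ has a unique maximal submodule, so it is indecomposable and its endomorphism ring is local.
By the Crawley--J\'onsson--Warfield theorem \cite[26.5, 26.6]{AndersonFuller92}, a direct summand of a direct sum of countably generated modules with local endomorphism rings is isomorphic to the direct sum of some of them.
This gives (a).

For (b), Zorn's lemma gives a maximal family $(L_i)$ of submodules of the form $R_k[P/V]$ whose sum $M_1$ is direct and whose finite partial sums are direct summands of $M$.
Regard retractions onto the finite partial sums as a net of maps from $M$ to the compact module $\prod L_i$.
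A cluster point for pointwise convergence is a homomorphism $M \to \prod L_i$ which is the inclusion on $M_1$.
Now $M_1$ is a direct summand of $\prod L_i$.
Indeed, only finitely many isomorphism types $L$ occur, and $L \otimes R_k^{(I)}$ is a direct summand of $L \otimes R_k^I$ because free $R_k$-modules are injective.
Thus $M_1$ has a complement in $M$, and the complement is as required by maximality.
\end{proof}

The second fact is Coleman's lemma~\cite{Coleman64}.

\begin{lem}\label{lem:Coleman}
Let $T$ be a finite normal $p$-subgroup of a group $G$ and $v$ a unit of $FG$ normalizing $T$.
Let $Y \subseteq G$ be a union of cosets of $T$ on which the coefficients of $v$ have non-zero sum.
Then $g^{-1}v$ centralizes $T$ for some $g \in Y$.
\end{lem}
\begin{proof}
The group $T$ acts on $Y$ by $g \mapsto t^{-1}g(v^{-1}tv)$, and the coefficients of $v$ are constant on orbits.
Since their sum is non-zero in $F$, there is a fixed point $g$.
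Then $g$ and $v$ induce the same automorphism of $T$.
\end{proof}

The next two lemmas turn modular units into group elements.
The first uses a logarithmic derivative, computed after lifting from $F$ to $R_k$.

\begin{lem}\label{lem:abelian}
Let $A$ be a finite abelian $p$-group.
There is a homomorphism $\rho \colon 1 + \Delta(FA) \to A$ which is the identity on $A$ and commutes with all automorphisms of $A$.
\end{lem}
\begin{proof}
Choose $k$ with $A^{p^k} = 1$ and let $A^+$ be $A$ written additively, as an $R_k$-module.
The $R_k$-linear map $\partial \colon R_kA \to R_kA \otimes A^+$ with $\partial a = a \otimes a$ for $a \in A$ is a derivation.
Let $\tau \colon R_kA \otimes A^+ \to A^+$ send $\sum_a a \otimes m_a$ to $m_1$.
Then $\tau\partial = 0$.
The map $u \mapsto \tau(u^{-1}\partial u)$ is a homomorphism $(R_kA)^\times \to A^+$, it sends $a$ to $a$, and it commutes with automorphisms of $A$.
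Since $p^i/i$ is $p$-integral for $i \geq 1$, its value at $1 - px$ is
\begin{equation*}
-\sum_{i \geq 1} p^i\, \tau(x^{i-1}\partial x) = -\sum_{i \geq 1} \frac{p^i}{i}\, \tau\partial(x^i) = 0.
\end{equation*}
Hence it factors through $(R_kA)^\times/(1 + pR_kA) = (FA)^\times$.
\end{proof}

The second uses the exponential of the trace of the logarithm as a determinant.
Its integrality comes from a product over cyclic words, an argument used for free groups in \cite{Kontsevich11, KasselReutenauer14}.

\begin{lem}\label{lem:det}
Let $A$ be a finite central $p$-subgroup of a group $C$ such that $C/A$ is torsion-free, and set $\ideala = \Delta(FA)$.
There is a homomorphism $\delta \colon 1 + \ideala FC \to 1 + \ideala$ which is the identity on $1 + \ideala$ and commutes with all automorphisms of $C$.
\end{lem}
\begin{proof}
If all $\lambda_g$ lie in $\ideala^i$, where $i \geq 1$, then $1 - \sum \lambda_g g \equiv \prod (1 - \lambda_g g)$ modulo $\ideala^{i+1}FC$.
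So $1 + \ideala FC$ is generated by the elements $1 - \lambda g$ with $\lambda \in \ideala$ and $g \in C$.
As $A$ is characteristic in $C$, it suffices to construct a homomorphism with
\begin{equation}\label{eq:generators}
\delta(1 - \lambda g) =
\begin{cases}
1 - \lambda g & \text{if } g \in A, \\
1 & \text{if } g \notin A.
\end{cases}
\end{equation}

Let $\pr \colon \QQ C \to \QQ A$ delete the group elements outside $A$.
It is $\QQ A$-linear, and $\pr(xy) = \pr(yx)$ because $A$ is central.
For a power series $u$ over $\QQ C$ in finitely many central variables, with constant term~$1$, set $\Det(u) = \exp(\pr(\log u))$.
If $\mathcal{E}$ is the derivation multiplying each homogeneous part by its degree, then $\mathcal{E}\pr(\log u) = \pr(u^{-1}\mathcal{E}u)$.
The right-hand side turns products into sums, so $\Det$ is multiplicative.

Fix a transversal $Y \ni 1$ for $A$ in $C$ and variables $t_y$ for $y \in Y$, of which all but finitely many are set to zero.
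For a word $w = (y_1, \dotsc, y_n)$ write $t_w = t_{y_1} \dotsm t_{y_n}$ and $g_w = y_1 \dotsm y_n$.
Every non-empty word is uniquely a power of a primitive word, and a primitive word of length $n$ has $n$ distinct rotations.
Therefore
\begin{equation*}
\pr \log\Bigl(1 - \sum_y t_y y\Bigr) = -\sum_{w} \sum_{j \geq 1} \frac{1}{j}\, t_w^j \pr(g_w^j),
\end{equation*}
where $w$ runs over the primitive words up to rotation.
Since $C/A$ is torsion-free, $g_w^j \in A$ only if $g_w \in A$.
Hence
\begin{equation*}
D(t) \coloneqq \Det\Bigl(1 - \sum_y t_y y\Bigr) = \prod_{w \,:\, g_w \in A} (1 - t_w g_w)
\end{equation*}
has coefficients in $\ZZ A$.
As $\ideala$ is nilpotent, we can define $\delta(1 - \sum \lambda_y y) = D(\lambda)$ for $\lambda_y \in \ideala$, and then \eqref{eq:generators} holds.

With a second set of variables, write $(1 - \sum t_y y)(1 - \sum t'_y y) = 1 - \sum t''_y y$, where the $t''_y \in \ZZ A[t, t']$ have no constant term.
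Since $\pr$ is $\QQ A$-linear and $\Det$ is multiplicative, $D(t)D(t') = D(t'')$.
This is an identity of power series over $\ZZ A$, and specializing it shows that $\delta$ is a homomorphism.
\end{proof}

\begin{prop}\label{prop:retraction}
Let $T$ be a finite normal $p$-subgroup of a group $G$ such that $C_G(T)/Z(T)$ is torsion-free.
Set $J = \Delta(FT)FG$ and let $K$ be the centralizer of $T$ in $1 + J$.
Then there is a homomorphism $r \colon GK \to G$ which is the identity on $G$ and satisfies $r(v) \equiv v \bmod J$ for all $v \in GK$.
\end{prop}
\begin{proof}
Set $C = C_G(T)$ and $A = Z(T)$.
The centralizer of $T$ in $FG$ is spanned by the sums of the $T$-conjugacy classes in $G$.
Let $\Br$ be the Brauer map from this centralizer to $FC$, which deletes the group elements outside $C$.
It is multiplicative, since for $c \in C$ the pairs $(g, h) \notin C \times C$ with $gh = c$ fall into $T$-orbits of length divisible by~$p$.
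The sum of a non-singleton $T$-class lies in $J$, so $\Br(v) \equiv v \bmod J$.
Thus $\Br(K)$ lies in $1 + (J \cap FC) = 1 + \Delta(FA)FC$.

By Lemmas~\ref{lem:abelian} and~\ref{lem:det}, the homomorphism $r_0 = \rho \circ \delta \circ \Br \colon K \to A$ commutes with conjugation by $G$ and is the identity on $A = G \cap K$.
Hence $r(gv) = g\,r_0(v)$, for $g \in G$ and $v \in K$, is a well-defined homomorphism with the stated properties.
\end{proof}

The last lemma of this section will replace the conjugacy theorems that fail for infinite groups.

\begin{lem}\label{lem:pieces}
Let $Q$ be a torsion-free group and $FQ = L_1 \oplus \dotsb \oplus L_n$ a decomposition into non-zero subspaces which are permuted by left and by right multiplication with elements of $Q$.
Then $1 \in L_i$ for some $i$.
\end{lem}
\begin{proof}
The projections $e_i$ onto the $L_i$ commute with left and right multiplication by a subgroup $Q_0$ of finite index.
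Let $A$ consist of the elements of $Q$ with finitely many conjugates.
This is an abelian subgroup because $Q$ is torsion-free \cite[Lemma~4.1.6]{Passman77}.
An element of $FQ$ lies in $FA$ exactly when it is centralized by a subgroup of finite index in $Q$, so $e_i(FA) \subseteq FA$.
Take a transversal for $A \cap Q_0$ in $A$, and let $B$ be generated by this finite set and the supports of its images under the $e_i$.
Then $e_i(FB) \subseteq FB$.
Passing to $B$ and the non-zero spaces $L_i \cap FB$, we may assume that $Q$ is free abelian of finite rank.

The domain $FQ$ is not a direct sum of two non-zero ideals, so $Q$ permutes the $L_i$ transitively.
The stabilizer $Q_1$ of $L_1$ has index $n$, and the free $FQ_1$-module $FQ$ of rank $n$ is a direct sum of $n$ copies of $L_1$.
So $L_1$ is projective of rank one over the unique factorization domain $FQ_1$, and hence $L_1 = \ell FQ_1$ for some $\ell$.
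Then $\ell FQ = FQ$.
As a unit of a Laurent polynomial ring, $\ell$ is a scalar multiple of some $q \in Q$, and $1 \in L_1q^{-1}$.
\end{proof}

\section{Approximation by permutation modules}\label{sec:Approximation}

The goal of this section is the following result.

\begin{prop}\label{prop:Weiss}
Let $S$ and $T$ be finite $p$-groups, where the exponent of $S$ divides $p^e$, and let $k \geq 1$.
Let $M$ be an $R_{k+e}[S \times T]$-module which is free over $R_{k+e}T$ and such that $S$ acts trivially on $M_T$.
Then $M/p^kM$ is a permutation module.
\end{prop}

Its analogue for lattices over the $p$-adic integers is a case of the theorem of Weiss~\cite{Weiss88}, which MacQuarrie--Symonds--Zalesskii~\cite{MacQuarrieSymondsZalesskii20} extended to pseudocompact lattices of infinite rank.
We follow Weiss in reducing to a central subgroup of order~$p$.
The new point is that only $e$ powers of $p$ are lost, regardless of the orders of $S$ and $T$.

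Let $Z = \langle z \rangle$ have order $p$ and set $\pi = z - 1$.
The ring $R_kZ$ is local with maximal ideal $(p, \pi)$, and a bar will denote reduction modulo this ideal.
The annihilator of $\pi$ is generated by $\hat z = 1 + z + \dotsb + z^{p-1}$, and $O_k = R_kZ/(\hat z)$ is isomorphic to $\ZZ[\zeta]/(p^k)$ for a primitive $p$-th root of unity~$\zeta$.
Set $n = k(p-1)$.
Since $p$ and $(\zeta - 1)^{p-1}$ are associates, we have $\pi^{n-1} \neq 0 = \pi^n$ in $O_k$, while in $R_kZ$ we have
\begin{equation}\label{eq:pi}
\pi^n \neq 0 = \pi^{n+1} \qquad \text{and} \qquad p\pi = \epsilon\pi^p \quad \text{for a unit } \epsilon.
\end{equation}
We treat endomorphisms of free modules as column-finite matrices.
An endomorphism of a free $R_kZ$-module is called \emph{$Z$-diagonal} if in some basis it is diagonal with diagonal entries in $Z$.
We write $\ad(a)b = [a, b] = ab - ba$ and recall that in characteristic $p$
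\begin{equation}\label{eq:ad}
\sum_{i=0}^{p-1} a^i b a^{p-1-i} = \ad(a)^{p-1}b, \qquad \ad(a)^p = \ad(a^p).
\end{equation}

First, we extract a polynomial equation from a power relation.
This is the step that resembles~\cite{MargolisSakurai25}.

\begin{lem}\label{lem:power}
Let $\sigma$ be an automorphism of a free $R_{k+1}Z$-module $L$ with $\sigma^p = 1$ which acts on $L/\pi L$ as $1 + pc$ for some $c$.
If $p = 2$, assume that $\bar c$ is nilpotent.
Then $\sigma$ is $Z$-diagonal on $L/p^kL$.
\end{lem}
\begin{proof}
On $L/\pi L$ we have $0 = (1 + pc)^p - 1 = p^2cw$, where $w \equiv 1 \bmod p$ for odd $p$ and $w = 1 + c$ for $p = 2$.
In both cases $w$ is invertible, so $p^2c = 0$ and $pc \equiv 0 \bmod p^k$.
Thus on $L$ we can write
\begin{equation*}
\sigma = 1 + \pi d + p^k b,
\end{equation*}
and $\bar b = \bar c$ if $k = 1$.
Set $\lambda_i = 1 + z + \dotsb + z^{i-1}$ for $0 \leq i < p$ and $f(t) = \prod_i (t - \lambda_i)$.
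Then $(1 + \pi t)^p - 1 = \pi^p f(t)$ over $\ZZ Z$, as one sees from $z \mapsto 1$ and $z \mapsto \zeta$.
By \eqref{eq:ad}, and by \eqref{eq:pi} for the ring $R_{k+1}Z$,
\begin{equation*}
0 = \sigma^p - 1 = \pi^p f(d) + p^k\pi^{p-1}\ad(d)^{p-1}b = \pi^p\bigl(f(d) + \epsilon^k\pi^{n-1}\ad(d)^{p-1}b\bigr),
\end{equation*}
where still $n = k(p-1)$.
The annihilator of $\pi^p$ in $R_{k+1}Z$ is $(\hat z, p^k)$.
So over $O_k$ we obtain
\begin{equation}\label{eq:key}
f(d) = -\epsilon^k\pi^{n-1}\ad(d)^{p-1}b.
\end{equation}

We claim that both sides vanish.
Suppose $n > 1$.
Reducing \eqref{eq:key} gives $\bar d^p = \bar d$.
Since $f(d)$ commutes with $d$, we also get $\pi^{n-1}\ad(d)^pb = 0$ over $O_k$.
Hence $[\bar d, \bar b] = \ad(\bar d)^p\bar b = 0$, and the right-hand side of \eqref{eq:key} is zero.
Suppose $n = 1$, so that $p = 2$, $k = 1$ and $O_k = F$.
Then \eqref{eq:key} says that $m = \bar d^2 + \bar d$ equals $[\bar b, \bar d]$.
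It follows that $[\bar b, m] = m\bar d + \bar d m + m = m$.
As $\bar b$ is nilpotent, so is $\ad(\bar b)$, and $m = 0$.

The $\bar\lambda_i$ are distinct, so over $O_k$ we have $d = \sum \lambda_i e_i$ with orthogonal idempotents $e_i$ whose sum is~$1$.
Lift them to such idempotents over $R_kZ$.
Since $\pi\hat z = 0$, we get $\sigma = 1 + \pi\sum \lambda_i e_i = \sum z^i e_i$ on $L/p^kL$.
The images of the $e_i$ are free, and the lemma follows.
\end{proof}

The next two lemmas share their setting.

\begin{hyp}\label{hyp:module}
We assume the following.
\begin{itemize}
\item $P$ is a finite $p$-group containing $Z$ in its center.
\item $M$ is an $R_kP$-module which is free over $R_kZ$.
\item $\bar M = M/(pM + \pi M)$ is a permutation $FP$-module.
\end{itemize}
\end{hyp}

By Lemma~\ref{lem:summand}(a), these assumptions pass to direct summands of $M$.
Note that if $\sigma \in P$ acts trivially on $\bar M$, then $M$ is a permutation module for $\langle \sigma, z \rangle$ if and only if $\sigma$ is $Z$-diagonal on $M$.

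\begin{lem}\label{lem:split}
Under Hypothesis~\ref{hyp:module}, suppose that $M$ is a permutation module for every proper subgroup of $P$ containing $Z$.
Then $M = M_1 \oplus L$, where $M_1$ is a permutation module and $P$ acts trivially on $\bar L$.
\end{lem}
\begin{proof}
Let $X$ be a $P$-stable basis of $\bar M$.
By Lemma~\ref{lem:summand}, it suffices to find a direct summand $R_k[P/V]$ of $M$ whenever some $x \in X$ has stabilizer $U \neq P$.
As $Z \leq U$, there is a $U$-stable basis $Y$ of $M$, and its image $\bar Y$ is a basis of $\bar M$.
For a $U$-fixed vector $v \in \bar M$ set $\Tr(v) = \sum_{g \in P/U} gv$.
The coordinate function $\xi$ of $x$ with respect to $X$ is $U$-invariant, and $\xi(\Tr(x)) = 1$.

Write $x$ as a linear combination of sums of $U$-orbits on $\bar Y$.
If $\bar y \in \bar Y$ has stabilizer $U' < U$, then $\xi \circ \Tr$ sends its orbit sum to $\sum_{g \in P/U'} \xi(g\bar y)$.
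This is zero, since the summands are constant on the $U$-orbits on $P/U'$ and $U$ has no fixed point there.
So there is $y \in Y$ such that $\bar y$ is fixed by $U$ and $\xi(\Tr(\bar y)) \neq 0$.
As $\Tr(\bar y)$ is fixed by $U$ and $\xi$ kills the sums of non-singleton $U$-orbits, $\Tr(\bar y)$ has a non-zero coefficient at $\bar y'$ for some $y' \in Y$ with $\bar y'$ fixed by $U$.

Let $V$ and $V'$ be the stabilizers of $y$ and $y'$ in $U$, so that $U = V \times Z = V' \times Z$.
Let $\eta$ and $\bar\eta$ be the coordinate functions of $y'$ and $\bar y'$ with respect to $Y$ and $\bar Y$.
Consider the $R_kP$-homomorphisms
\begin{equation*}
R_k[P/V] \xrightarrow{\ \alpha\ } M \xrightarrow{\ \alpha'\ } R_k[P/V'], \qquad \alpha(gV) = gy, \quad \alpha'(m) = \sum_{g \in P/V'} \eta(g^{-1}m)\, gV'.
\end{equation*}
Modulo $p$, the coefficient sum of $\alpha'(y)$ is $\sum_{g \in P/U} \bar\eta(g^{-1}\bar y)$.
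The function $g \mapsto \bar\eta(g\bar y)$ is constant on double cosets of $U$, and each of these contains equally many left and right cosets.
So this sum equals $\bar\eta(\Tr(\bar y)) \neq 0$, and $\alpha'(y)$ lies outside the unique maximal submodule of $R_k[P/V']$.
Hence $\alpha'\alpha$ is a surjection between finite modules of the same order, and $\alpha$ splits.
\end{proof}

\begin{lem}\label{lem:local}
Under Hypothesis~\ref{hyp:module}, suppose that $M$ is a permutation module for $\langle \sigma, z \rangle$ for every $\sigma \in P$.
Then $M$ is a permutation module for $P$.
\end{lem}
\begin{proof}
By induction on $|P|$ and Lemmas~\ref{lem:split} and~\ref{lem:summand}(a), we may assume that $P$ acts trivially on $\bar M$.
Then every $\sigma \in P$ is $Z$-diagonal, and we have to diagonalize them simultaneously.

Write $\sigma = 1 + \pi d(\sigma)$.
Then $\bar d$ is a homomorphism from $P$ to the additive group of $\End(\bar M)$, and every $a$ in its image satisfies $a^p = a$.
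For $a$ and $a'$ in the image, $(a + \lambda a')^p - a^p - \lambda^p a'^p$ is a polynomial in $\lambda$ of degree less than $p$ which vanishes on $F$.
Its linear coefficient $\ad(a)^{p-1}a'$ is therefore zero, and $[a, a'] = \ad(a)^pa' = 0$ by \eqref{eq:ad}.
Lifting a basis of common eigenvectors, we get a decomposition $M = \bigoplus M_\chi$ into free $R_kZ$-modules, indexed by $\chi \in \Hom(P, F)$, with the following property.
If $\sigma_0$ acts on $M_\chi$ as $z^{\chi(\sigma)}$, then $\sigma \equiv \sigma_0 \bmod \pi^2$ for all $\sigma \in P$.
Here we used $p\pi \in (\pi^2)$ from \eqref{eq:pi}.

Suppose that $\sigma = \sigma_0 + \pi^i c(\sigma)$ for all $\sigma \in P$, where $2 \leq i \leq n$.
Then $\bar c$ is also a homomorphism to the additive group of $\End(\bar M)$.
Let $\bar c_{\chi\chi'}(\sigma) \colon \bar M_{\chi'} \to \bar M_\chi$ be the blocks of $\bar c(\sigma)$, and suppose that $\chi(\sigma) = \chi'(\sigma) = j$.
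In a basis diagonalizing $\sigma$, let $e_j$ be the projection onto the span of the vectors with entry $z^j$.
For $v \in M_{\chi'}$ we have
\begin{equation*}
0 = e_j(\sigma - z^j)v = \pi^i e_j c(\sigma) v,
\end{equation*}
so $\bar e_j \bar c(\sigma)\bar v = 0$.
Since $\bar e_j$ is the spectral projection of $\bar d(\sigma)$ for the eigenvalue $j$, we get $\bar c_{\chi\chi'}(\sigma) = 0$.

Thus $\bar c_{\chi\chi'}$ vanishes on the kernel of $\chi - \chi'$, and so it equals $(\chi - \chi')\bar b_{\chi\chi'}$ for some linear map $\bar b_{\chi\chi'}$.
If $b$ lifts the endomorphism with these blocks, then $\bar c(\sigma) = [\bar d(\sigma), \bar b]$ for all $\sigma$.
For $w = 1 + \pi^{i-1}b$ we find
\begin{equation*}
w\sigma w^{-1} \equiv \sigma + \pi^i[b, d(\sigma)] \equiv \sigma_0 \mod \pi^{i+1}.
\end{equation*}
Replacing each $M_\chi$ by $w^{-1}M_\chi$ thus increases $i$.
As $\pi^{n+1} = 0$, we eventually reach $\sigma = \sigma_0$ for all $\sigma \in P$.
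\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Weiss}]
We use induction on the order of $P = S \times T$, for all $k$ and $e$ at once.
The claim is clear if $S = 1$ or $T = 1$.
Otherwise $e \geq 1$, and we choose $Z = \langle z \rangle \leq Z(T)$ of order $p$.
Induction applied to $M/\pi M$ and $S \times T/Z$ shows that $\bar M$ has a $P$-stable basis $X$.
By Lemma~\ref{lem:local}, it suffices to prove that $M/p^kM$ is a permutation module for $U = \langle \sigma, z \rangle$, where $\sigma = (s, t) \in P$ is arbitrary.

Apply induction to $\langle s^p \rangle \times T$, with $k + 1$ and $e - 1$ in place of $k$ and $e$.
It shows that $M/p^{k+1}M$ is a permutation module for $\langle \sigma^p, z \rangle$, a group which contains all proper subgroups of $U$ containing $Z$.
By Lemma~\ref{lem:split},
\begin{equation}\label{eq:decomposition}
M/p^{k+1}M = M_1 \oplus L
\end{equation}
as $U$-modules, where $M_1$ is a permutation module and $\sigma$ acts trivially on $\bar L$.
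On $L$ the element $\sigma^p$ is $Z$-diagonal by Lemma~\ref{lem:summand}(a).
Modulo $p$ it has the form $(1 + \pi d)^p = 1$, so $\sigma^p = 1$ on $L$.
Now Lemma~\ref{lem:power} finishes the proof, once we verify for $p = 2$ that $\bar c$ is nilpotent, where $\sigma = 1 + 2c$ on $L/\pi L$.

Let $p = 2$.
For an $R_2\langle \sigma \rangle$-module $W$ which is free over $R_2$, set $\bar W = W/2W$ and define two maps
\begin{equation*}
\iota, \beta \colon \{\, \bar v \in \bar W \mid \sigma\bar v = \bar v \,\} \to \bar W/(\sigma - 1)\bar W.
\end{equation*}
Here $\iota(\bar v)$ is the class of $\bar v$, and $\beta(\bar v)$ is the class of $\bar w$, where $v$ lifts $\bar v$ and $(\sigma - 1)v = 2w$.
Both maps are well defined and natural in $W$.

Take $W = M/(4M + \pi M)$, so that $\bar W = \bar M$, and let $B$ be the image of $\iota$.
We use the decomposition of $W$ induced by \eqref{eq:decomposition}.
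On the first summand $\beta = 0$, because orbit sums lift to fixed vectors.
On the second $\iota = 1$ and $\beta = \bar c$.
Hence $\beta = \gamma\iota$ for a unique endomorphism $\gamma$ of $B$, namely $\gamma = 0 \oplus \bar c$.
By naturality, $\gamma$ commutes with the centralizer $C$ of $\sigma$ in $T/Z$.

The set $X^\sigma$ of fixed points of $\sigma$ on $X$ gives a basis of $B$.
Since $\sigma$ acts trivially on $M_T/4M_T$, naturality for $W \to M_T/4M_T$ shows that $\gamma(B)$ lies in the kernel of $B \to F[X/T]$.
As $T/Z$ acts freely on $X$, two points of $X^\sigma$ in the same $T$-orbit lie in the same $C$-orbit.
So this kernel is $\Delta(FC)B$.
Thus $\gamma^j(B) \subseteq \Delta(FC)^jB$ for all $j$, and $\bar c$ is nilpotent.
\end{proof}

\section{Proof of main theorem}\label{sec:Main}

We now prove Theorem~\ref{main:A}, treating one prime at a time.
Factoring out the torsion of $G$ at the other primes will lead to the following situation.

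\begin{hyp}\label{hyp:main}
We assume the following.
\begin{itemize}
\item $T$ is a finite normal $p$-subgroup of a group $G$, and $Q = G/T$ is torsion-free.
\item $\theta \colon H \to Q$ is a surjective group homomorphism with finite kernel $S$.
\item $\psi \colon \ZZ H \to \ZZ G$ is a ring homomorphism such that $\psi(h)$ maps to $\theta(h)$ in $\ZZ Q$ for all $h \in H$.
\item The elements $\psi(s) - 1$ with $s \in S$ generate $\Delta(\ZZ T)\ZZ G$ as a right ideal.
\end{itemize}
We set $J = \Delta(FT)FG$, and write $\psi$ also for its reductions modulo powers of $p$.
\end{hyp}

\begin{prop}\label{prop:oneprime}
Under Hypothesis~\ref{hyp:main}, $\theta$ lifts to a homomorphism $\varphi \colon H \to G$ with $\varphi(S) = T$.
\end{prop}

We first move $\psi(S)$ into $T$ without changing $\psi$ modulo $J$.

\begin{lem}\label{lem:conjugate}
Under Hypothesis~\ref{hyp:main}, there are $u \in 1 + J$ and a homomorphism $f \colon S \to T$ such that $u^{-1}\psi(s)u = f(s)$ in $FG$ for all $s \in S$.
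\end{lem}
\begin{proof}
Let $p^e$ be the largest power of $p$ dividing $|S|$ and set $M = R_{1+e}G$.
The image $S_0$ of $S$ in $M$ lies in $1 + \Delta(R_{1+e}T)M$, where every element has $p$-power order.
So $|S_0|$ divides $p^e$.
Let $S_0 \times T$ act on $M$ by $(s, t)m = smt^{-1}$.
Then $M$ is free over $R_{1+e}T$, and $S_0$ acts trivially on $M_T = R_{1+e}Q$.
By Proposition~\ref{prop:Weiss}, $FG$ has a basis $X$ which is stable under left multiplication by $\psi(S)$ and right multiplication by $T$.
The group $T$ acts freely on $X$, and $X/T$ is a basis of $FQ$.
Hence $S$ fixes every $T$-orbit, and each $x \in X$ defines a homomorphism $f_x \colon S \to T$ by $\psi(s)x = xf_x(s)$.
Note that $f_{xt}(s) = t^{-1}f_x(s)t$ for $t \in T$.

For a homomorphism $f \colon S \to T$ set
\begin{equation*}
M_f = \{\, m \in FG \mid \psi(s)m = mf(s) \text{ for all } s \in S \,\}
\end{equation*}
and let $L_f$ be its image in $FQ$.
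The space $M_f$ is spanned by the orbit sums for the action $x \mapsto \psi(s)xf(s)^{-1}$ of $S$ on $X$.
Each orbit has $p$-power length and lies in one $T$-orbit, so only fixed points contribute to $L_f$.
Thus $L_f$ is spanned by the basis elements $xT$ for which $f_x$ is $T$-conjugate to $f$.
In particular, $FQ$ is the direct sum of the distinct non-zero spaces $L_f$, of which there are finitely many.

For $h \in H$ and $g \in G$ we have $\psi(h)M_f\,g = M_{f'}$, where $f'(s) = g^{-1}f(h^{-1}sh)g$.
Since $\theta$ is surjective, the spaces $L_f$ are permuted by left and right multiplication with $Q$.
By Lemma~\ref{lem:pieces}, some $L_f$ contains~$1$.
So $M_f$ contains an element $u \in 1 + J$, and $u$ is a unit because $J$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:oneprime}]
Take $u$ and $f$ from Lemma~\ref{lem:conjugate} and set $\psi'(h) = u^{-1}\psi(h)u \in FG$ for $h \in H$.
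The elements $f(s) - 1$ generate $u^{-1}Ju = J$ as a right ideal, so $f(S) = T$.
As $S$ is normal in $H$, every $\psi'(h)$ normalizes $T$.
Moreover, $\psi'(h)$ maps to $\theta(h)$ in $FQ$, so its coefficients on the coset $\theta(h)$ of $T$ have sum~$1$.
By Lemma~\ref{lem:Coleman}, there is $g$ in this coset such that $g^{-1}\psi'(h)$ lies in the centralizer $K$ of $T$ in $1 + J$.
Thus $\psi'(H) \leq GK$.

The group $C_G(T)/Z(T)$ embeds in $Q$, so Proposition~\ref{prop:retraction} provides $r \colon GK \to G$.
Then $\varphi = r \circ \psi'$ lifts $\theta$ and agrees with $f$ on $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:A}]
Let $\psi \colon \ZZ H \to \ZZ G$ be a normalized isomorphism.
By the assumption on units, its composite with $\ZZ G \to \ZZ Q$ is the linear extension of a homomorphism $\theta \colon H \to Q$, and $\theta$ is surjective.
Let $S$ be the kernel of $\theta$.
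Comparing kernels of ring homomorphisms gives
\begin{equation*}
\psi(\Delta(\ZZ S)\ZZ H) = \Delta(\ZZ T)\ZZ G.
\end{equation*}
The left annihilator of $\Delta(\ZZ S)\ZZ H$ is zero if $S$ is infinite.
Otherwise it is generated by the sum of the elements of $S$, and its image under the augmentation is $|S|\ZZ$.
The same applies to $T$, so $|S| = |T|$.
If $T = 1$, we are done.

For each prime $p$ dividing $|T|$, let $T_{p'}$ be the Hall $p'$-subgroup of $T$, which is normal in $G$.
The composite of $\psi$ with $\ZZ G \to \ZZ[G/T_{p'}]$ satisfies Hypothesis~\ref{hyp:main}.
By Proposition~\ref{prop:oneprime}, $\theta$ lifts to $\varphi_p \colon H \to G/T_{p'}$ with $\varphi_p(S) = T/T_{p'}$.
Since $T$ is the direct product of its Sylow subgroups, $G$ is the fiber product of the groups $G/T_{p'}$ over $Q$.
So the $\varphi_p$ combine to a homomorphism $\varphi \colon H \to G$ lifting $\theta$.
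The subgroup $\varphi(S)$ of $T$ maps onto every $T/T_{p'}$, and therefore equals $T$.
As $|S| = |T|$, the map $\varphi$ induces isomorphisms $S \to T$ and $H/S \to Q$.
Hence $\varphi$ is an isomorphism.

Finally, let $G$ be finitely generated and nilpotent.
Its torsion elements form a finite normal subgroup $T$.
The torsion-free nilpotent group $Q = G/T$ is locally indicable, so all units of $\ZZ Q$ have the form $\pm q$ by Higman~\cite{Higman40}.
\end{proof}

\section{Finite ground rings}\label{sec:Finite}

For finite $p$-groups, Proposition~\ref{prop:Weiss} gives a conjugacy theorem directly.

\begin{lem}\label{lem:finite}
Let $S$ and $H$ be finite $p$-groups, where the exponent of $S$ divides $p^e$, and let $\psi$ be a homomorphism from $S$ to the normalized units of $R_{k+e}H$.
Then there are a homomorphism $f \colon S \to H$ and a unit $u \in R_kH$ with $\psi(s) = uf(s)u^{-1}$ in $R_kH$ for all $s \in S$.
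\end{lem}
\begin{proof}
Let $S \times H$ act on $R_{k+e}H$ by $(s, h)m = \psi(s)mh^{-1}$.
By Proposition~\ref{prop:Weiss}, $R_kH$ has a stable basis.
It is a single orbit $uH$, as $H$ acts freely on it.
Since it spans the finite ring $R_kH$, the element $u$ is a unit, and $\psi(s)u = uf(s)$ defines $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:B}]
In both parts $|H| = |G|$.
Part (a) is Lemma~\ref{lem:finite} with $S = G$; here $f$ is injective because the given map remains an isomorphism modulo $p^k$.
The last assertion of (a) holds since units of $R_kH$ lift to $p$-adic units.

For (b), normalize the isomorphism and apply Lemma~\ref{lem:finite} with $S = N$ and $k = 1$.
After conjugation we obtain a normalized isomorphism $\psi \colon FG \to FH$ which maps $N$ onto a subgroup $T$ of $H$.
Then $J = \Delta(FT)FH$ is the image of $\Delta(FN)FG$, so it is a two-sided ideal and $T = H \cap (1 + J)$ is normal in $H$.
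Since $C_G(N) \leq N$, the sum of every $N$-conjugacy class in $G$ lies in $F + \Delta(FN)FG$.
Hence the centralizer of $T$ in $FH$ lies in $F + J$.
It follows that $C_H(T) = Z(T)$, and that the group $K$ of normalized units centralizing $T$ lies in $1 + J$.

By Lemma~\ref{lem:Coleman} with $Y = H$, we have $\psi(G) \leq HK$.
Proposition~\ref{prop:retraction} now yields a homomorphism $r \circ \psi \colon G \to H$ which is injective on $N$.
As $Z(G) \leq N$, its kernel is trivial, and $G \cong H$.
\end{proof}

For instance, $\ZZ/4\ZZ$ suffices for every finite $2$-group with a self-centralizing elementary abelian normal subgroup.
The following example shows that the modulus in Theorem~\ref{main:B}(a) cannot be lowered.

\begin{exm}
Let $e, k \geq 1$ and $G = \langle x \rangle \times \langle y_1 \rangle \times \langle y_2 \rangle$, where $x$ has order $p^e$ and $y_1$, $y_2$ have order $p$.
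Set $v = 1 + p^{k-1}(y_1 - 1)(y_2 - 1) \in \ZZ G$.
Then $v^p \equiv 1 \bmod p^k$, and so $v^{p^e} \equiv 1 \bmod p^{k+e-1}$.
Hence $x \mapsto xv$, $y_i \mapsto y_i$ defines a normalized automorphism of $R_{k+e-1}G$.
In the commutative ring $R_kG$, the element $xv$ has at least three non-zero coefficients, so it is not conjugate to a group element.
\end{exm}

This example concerns an individual isomorphism, and it leaves open how large a modulus is needed to determine the group.
By \cite{GarciaLucasMargolisDelRio22} the field $\ZZ/2\ZZ$ is not enough, whereas $\ZZ/4\ZZ$ separates the known counterexamples by~\cite{MargolisSakurai25}.
Together with Theorem~\ref{main:B}(b), this suggests a final question.

\begin{prob}
Is every finite $p$-group determined by its group algebra over $\ZZ/p^2\ZZ$?
\end{prob}

\end{document}
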